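\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\Fq}{\overline{\mathbb{F}}_q}
\newcommand{\Qq}{\overline{\mathbb{Q}}_q}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
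\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{N}

\begin{document}

\title{Small and Large Fields of Rationality of Newforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a totally real field and an even weight $k\geq 4$. We prove that a positive proportion of the Hilbert newforms of squarefree level of norm $N$ have a field of rationality of degree $\gg \log q/\log\log N$, where $q$ is the largest prime factor of $N$. Over $\QQ$ this is $(\log N)^{1-o(1)}$ for almost all squarefree levels, whereas equidistribution arguments have given $\log\log N$. We also prove that small fields force large ones: apart from an explicit proportion, the newforms of degree at most $A$ are no more numerous than those of degree greater than $q^{c/A}$. The proof combines a count of Hecke eigensystems modulo $q$, a zero density estimate on $\GL_4$, and a determinant bound for the number of congruences inside a Galois-stable set of newforms.
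\end{abstract}

\maketitle

\section{Introduction}

The Hecke eigenvalues of a newform generate a number field, its field of rationality. We call the degree of this field the \emph{degree} of the newform. Serre \cite{Ser97} showed that forms of bounded degree have density zero as the level $N$ grows while staying prime to a fixed prime $p$. Binder \cite{Bin17} removed the auxiliary prime and treated all totally real fields. His theorem counts oldforms as well; for newforms it needs a hypothesis on the small primes in the level.

One would like to know how large the degree really is. Tsaknias's extension \cite{Tsa14} of Maeda's conjecture suggests $N^{1-\epsilon}$ at squarefree level. Effective forms of Serre's argument reach $\log\log N$. The reason is that the trace formula locates eigenvalues of $T_p$ only to within about $1/\log N$, while a nonzero eigenvalue of degree $d$ may be exponentially small in $d$. These arguments also need a small prime $p\nmid N$. Our aim is to replace $\log\log N$ by nearly $\log N$, for a positive proportion of the newforms of one fixed weight, with no assumption on small primes.

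Let $F$ be a totally real field of degree $n$ and let $k\geq 4$ be even. For a squarefree ideal $\nn$, let $B(\nn)$ be the set of Hilbert newforms of parallel weight $k$, level $\nn$ and trivial central character. Write $B(\nn)_{\leq A}$ and $B(\nn)_{>A}$ for the subsets of degree at most $A$ and greater than $A$. Our Main Theorem is the following.

\begin{thm}\label{main}
Fix $F$, $k$ and $\epsilon>0$. There are constants $c,N_0>0$ with the following property. Let $\nn$ be squarefree of norm $N\geq N_0$, let $q$ be a prime dividing $N$ to the exact power $q^e$, and let
$$1\leq A\leq c\,\frac{\log q}{\log\log N}.$$
Then
\begin{align}
\#B(\nn)_{\leq A}&\leq \Big(\Big(\frac{k}{2k-2}\Big)^{e}+\epsilon\Big)\,\#B(\nn),\label{mainA}\\
\#B(\nn)_{\leq A}&\leq \#B(\nn)_{>q^{c/A}}+\Big(\frac{1}{(k-1)^{e}}+\epsilon\Big)\,\#B(\nn).\label{mainB}
\end{align}
\end{thm}

Take $F=\QQ$ and $N$ prime. By \eqref{mainA}, a proportion at least $\frac{k-2}{2k-2}-\epsilon$ of the newforms have degree $\gg\log N/\log\log N$. This is about one third for $k=4$ and nearly one half for large $k$. Over a general $F$, at level $q\oo_F$, the proportion is at least $1-(2/3)^n-\epsilon$.

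Inequality \eqref{mainB} constrains the remaining forms. For instance, if the forms of bounded degree exceed the proportion $(k-1)^{-e}$ by a fixed amount, then a positive proportion of all newforms have degree at least a power of $q$. It also implies that, over $\QQ$ and at prime level, the geometric mean of all the degrees is at least $(\log N)^{1-1/(k-1)-o(1)}$ (Corollary \ref{mean}).

The main intermediate result says that a small Galois-stable set of newforms cannot contain many congruences. Congruence modulo $q$ is defined in Definition \ref{cong}.

\begin{thm}\label{sparse}
There is a constant $C=C(F,k)$ such that, for every squarefree $\nn$ of sufficiently large norm $N$, there is a set $\EE\subseteq B(\nn)$ with $\#\EE\leq N^{1/4}$ and the following property. If $q\mid N$ is prime and $T\subseteq B(\nn)\setminus\EE$ is a nonempty Galois-stable set containing $t$ disjoint pairs of newforms congruent modulo $q$, then
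$$t\log q\leq C\cdot\#T\cdot\log(\#T\cdot\log N).$$
\end{thm}

We play this against the fact that, when $q$ divides the level and $k\geq4$, most newforms are congruent modulo $q$ to another newform of the same weight and level (Proposition \ref{classes}).

Three lines of earlier work are close to ours.
\begin{itemize}
\item Royer \cite{Roy00} and Murty--Sinha \cite{MS09} made Serre's theorem effective. Bettin, Perret-Gentil and Radziwi\l\l\ \cite{BPR} found a newform of degree $\gg\log\log N/\log 2p$ for any prime $p\nmid N$. Sarnak and Zubrilina \cite{SZ24} sharpened the count of weight two forms of bounded degree.
\item The idea that a congruence modulo a large prime forces a large field goes back to Mazur; see \cite{DJR15,BM16}, and \cite{LS} for a related use of dihedral congruences. Billerey and Menares \cite{BM16} obtain in this way one Galois orbit of size $\gg\log N$, for prime levels in a set of lower density at least $3/4$. They use congruences with an Eisenstein series. We use congruences between cusp forms, which are numerous enough to affect a positive proportion of the space.
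\item Those congruences are known over $\QQ$. They come from the change of weight studied by Ash and Stevens \cite{AS86}. Calegari and Stein \cite{CS04} examined their effect on discriminants of Hecke algebras, and Conti and Gr\"af \cite{CG26} their depth and their relation to Atkin--Lehner signs. We prove the count we need over $F$.
\end{itemize}
The use of a density estimate in place of the Riemann hypothesis, to separate most automorphic forms by small primes, follows Duke--Kowalski \cite{DK00} and Kowalski--Michel \cite{KM02}.

We do not prove that newforms of bounded degree have density zero along every sequence of levels, and we are far from the conjectured degree. The method gives nothing in weight two. It also needs one prime factor of $N$ larger than a suitable power of $\log N$, so the levels $2\cdot3\cdot5\cdots p$ singled out in \cite{Bin17} are not covered. It does apply once such a level is multiplied by one large prime (Corollary \ref{bounded}).

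The paper is arranged as follows. Section \ref{s2} contains the determinant bound. Section \ref{s3} compares principal series of $\PGL_2$ over a finite field, and Section \ref{s4} uses the comparison to count eigensystems modulo $q$. Theorem \ref{sparse} is proved in Section \ref{s5}, and the Main Theorem in Section \ref{s6}.

\subsection{Notation and Conventions}
\begin{itemize}
\item Implied constants depend only on $F$ and $k$ unless $\epsilon$ is present. The ring of integers of $F$ is $\oo=\oo_F$, and $\Nm$ is the absolute norm.
\item The level $\nn$ is squarefree, $N=\Nm\nn$ is large, and $q$ is a rational prime dividing $N$. The number of prime factors of $\nn$ is $\omega(\nn)$; recall that $2^{\omega(\nn)}=N^{o(1)}$.
\item We identify a newform with the cuspidal representation $\pi$ of $\PGL_2(\AAA_F)$ that it generates. For $\pp\nmid\nn$ we write $\lambda_\pi(\pp)$ for the trace of the Satake parameter, and put $a_\pi(\pp)=\Nm\pp^{(k-1)/2}\lambda_\pi(\pp)$.
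\item For each $q$ we fix an isomorphism $\CC\cong\Qq$.
\end{itemize}

\section{Preliminaries on Fields of Rationality}\label{s2}

The numbers $a_\pi(\pp)$ are totally real algebraic integers, and they generate the field of rationality $\QQ(\pi)$. The group $\Aut(\CC)$ permutes $B(\nn)$, with $a_{\sigma\pi}(\pp)=\sigma(a_\pi(\pp))$ \cite{Shi78}. By strong multiplicity one, the orbit of $\pi$ has $[\QQ(\pi):\QQ]$ elements. A union of orbits is called \emph{Galois-stable}. Every $\pi\in B(\nn)$ is tempered at all places \cite{Bla06}, so $|\lambda_\pi(\pp)|\leq2$.

\begin{defn}\label{cong}
Two newforms $\pi,\pi'\in B(\nn)$ are \emph{congruent modulo $q$} if $a_\pi(\pp)$ and $a_{\pi'}(\pp)$ have the same image in $\Fq$ for every $\pp\nmid q\nn$. A \emph{congruent pair} is a set of two distinct congruent newforms.
\end{defn}

\begin{lem}\label{det}
Let $T\subseteq B(\nn)$ be Galois-stable of cardinality $s\geq1$, and suppose it contains $t$ disjoint congruent pairs. Suppose that the matrix $(a_\pi(\pp))$, with $\pi\in T$, $\pp\nmid q\nn$ and $\Nm\pp\leq Y$, has rank $s$. Then
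$$q^t\leq(4sY^{k-1})^s.$$
\end{lem}

\begin{proof}
Choose an invertible $s\times s$ submatrix $M=(a_\pi(\pp_j))$, with rows indexed by $T$. The entries of $M^{\mathsf T}M$ are the sums $\sum_{\pi\in T}a_\pi(\pp_i)a_\pi(\pp_j)$. They are algebraic integers fixed by $\Aut(\CC)$, so they lie in $\ZZ$. The image of $M$ over $\Fq$ has $t$ disjoint pairs of equal rows. Hence $M^{\mathsf T}M$ has rank at most $s-t$ modulo $q$, and $q^t$ divides the nonzero integer $\det(M)^2$. Hadamard's inequality bounds this integer by $(4sY^{k-1})^s$.
\end{proof}

\section{Principal Series in Characteristic $q$}\label{s3}

In this section and the next, $q$ is large in terms of $F$ and $k$. In particular it is unramified in $F$. Write $\nn=\fs\mm$, where $\fs$ is the product of the prime factors of $\nn$ lying over $q$. Then $\Nm\fs=q^e$. Let $\Sigma$ be the set of the $e$ embeddings $F\to\Qq$ that induce a prime dividing $\fs$. We identify it with the set of ring homomorphisms $\oo/\fs\to\Fq$.

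We work in the Grothendieck group of $\Fq$-representations of $\PGL_2(\oo/\fs)$. There $O(x)$ denotes a difference of two representations of dimension $O(x)$. Let $I$ be the upper triangular subgroup, and let $\alpha\colon I\to(\oo/\fs)^\times$ be the ratio of the first diagonal entry to the second. Put $r=k/2-1$. For $m\in\{-r,\dots,r\}^\Sigma$ define
$$\alpha^m=\prod_{\tau\in\Sigma}(\tau\circ\alpha)^{m_\tau},\qquad P_m=\Ind_I^{\PGL_2(\oo/\fs)}\alpha^m,\qquad |m|=(|m_\tau|)_\tau.$$
Finally, set $\overline V_\Sigma=\bigotimes_{\tau\in\Sigma}(\Sym^{2r}\otimes\det^{-r})^\tau$, where the superscript means that matrices act through $\tau$.

\begin{lem}\label{local}
We have $P_0\otimes\overline V_\Sigma=\sum_mP_m$, and $P_m=P_{|m|}+O(q^{e-1})$ for every $m$.
\end{lem}

\begin{proof}
The composition factors of $\overline V_\Sigma|_I$ are the $\alpha^m$, one for each $m$. The projection formula gives the first identity.

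For the second it is enough to show that
\begin{equation}\label{PL}
P_m=L_m+O(q^{e-1}),\qquad L_m=\bigotimes_{\tau\in\Sigma}\big(\Sym^{q-1-2|m_\tau|}\otimes{\det}^{|m_\tau|}\big)^\tau,
\end{equation}
because $L_m$ depends only on $|m|$. By taking tensor products we may assume that $\kappa=\oo/\fs$ is a field. We use the filtration by degree, as in \cite{BS00}.

Let $R$ be the algebra of functions $\kappa^2\to\Fq$, with $(g\phi)(v)=\phi(vg)$ for row vectors $v$. It is generated by the functions $x_\tau,y_\tau$ obtained by applying $\tau$ to the two coordinates. The filtration by total degree in these generators is stable under $\GL_2(\kappa)$. Since $x_\tau^q$ and $y_\tau^q$ are again generators, the associated graded algebra is a quotient of $\bigotimes_\tau U^\tau$, where $U=\Fq[x,y]/(x^q,y^q)$. Both have dimension $q^{2e}$, so they are equal.

For $0\leq j\leq q-1$ the graded piece $U_j$ is $\Sym^j$, whose dual is $\Sym^j\otimes\det^{-j}$. Multiplication gives a perfect pairing $U_j\times U_{2q-2-j}\to U_{2q-2}=\det^{q-1}$. Therefore, for an integer $i$ of either sign with $|i|\leq r$,
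\begin{equation}\label{Uj}
U_{q-1+2i}\otimes{\det}^{-i}\cong\Sym^{q-1-2|i|}\otimes{\det}^{|i|}.
\end{equation}

Put $\chi=\prod_\tau\tau^{m_\tau}$, a character of $\kappa^\times$. Since $\prod_\tau\tau^{q-1}=1$, the center acts on $\bigotimes_\tau U^\tau_{q-1+2m_\tau}$ by $\chi^2$. The center has order prime to $q$, so this representation is a subquotient of
$$R(\chi^2)=\{\phi\in R:\phi(zv)=\chi(z)^2\phi(v)\text{ for }z\in\kappa^\times\}.$$
By \eqref{Uj}, $L_m$ is a subquotient of $R(\chi^2)\otimes(\chi^{-1}\circ\det)$. The map sending $\phi$ to the function $g\mapsto\phi((0,1)g)\chi(\det g)^{-1}$ takes the latter representation onto $P_{-m}$, with kernel of dimension at most one. Now $\dim P_{-m}=q^e+1$ and $\dim L_m=q^e+O(q^{e-1})$. As $L_m=L_{-m}$, this proves \eqref{PL}.
\end{proof}

\section{Counting Systems of Hecke Eigenvalues}\label{s4}

We now globalize Lemma \ref{local}.

\begin{prop}\label{classes}
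Let $N\to\infty$, with $q\geq\log N$.
\begin{enumerate}
\item The number of congruence classes modulo $q$ in $B(\nn)$ is at most
$$\Big(\Big(\frac k{2k-2}\Big)^e+o(1)\Big)\#B(\nn).$$
\item The number of classes of odd cardinality is at most $((k-1)^{-e}+o(1))\#B(\nn)$.
\end{enumerate}
\end{prop}

\subsection{Euler Characteristics}
Let $\delta\in\{0,1\}$ have the parity of $n$. Choose a quaternion algebra over $F$ that is split at all finite places and at exactly $\delta$ infinite places, and let $G$ be its unit group modulo the center. Thus $G(\AAA_F^\infty)=\PGL_2(\AAA_F^\infty)$. Put $K=\prod_\pp\PGL_2(\oo_\pp)$.

Let $V$ be a finite-dimensional continuous representation of $K$ over $\Fq$ or $\Qq$ that factors through the places dividing $q\nn$. Define $H^i(V)$ as the cohomology of $G(F)$ with coefficients in
$$\{\phi\colon G(\AAA_F^\infty)\to V\ :\ \phi(gu)=u^{-1}\phi(g)\text{ for }u\in K\}.$$
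The Hecke operators $T_\pp$ for $\pp\nmid q\nn$ act on $H^i(V)$, compatibly with long exact sequences.

By Shapiro's lemma, $H^i(V)=\bigoplus_jH^i(\Gamma_j,V)$ for finitely many groups $\Gamma_j\subseteq K$ that do not depend on $\nn$. They are finite if $\delta=0$, and are lattices in $\PGL_2(\mathbb R)$ if $\delta=1$. Each acts on a contractible cell complex with finite stabilizers and finitely many orbits of cells. As $q$ is large, the stabilizers have order prime to $q$. So $H^*(V)$ is computed by a finite complex, made of one subspace of $V$ for each orbit of cells, namely the invariants of the stabilizer twisted by the orientation character.

An \emph{eigensystem} is a function from the primes $\pp\nmid q\nn$ to $\Fq$. For an element $X$ of the free abelian group on eigensystems, let $\deg X$ be the sum of its coefficients and $\|X\|$ the sum of their absolute values. Call $X$ \emph{effective} if its coefficients are nonnegative. Define
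$$h(V)=\sum_i(-1)^{i+\delta}[H^i(V)],$$
where the bracket is the sum, with algebraic multiplicity, of the eigensystems of the $T_\pp$. In characteristic zero we first reduce the eigenvalues to $\Fq$. We need four properties of $h$.

\smallskip
(H1) \emph{The function $h$ is additive, and $\|h(V)\|\ll\dim V$.} This follows from the long exact sequence and the finite complex. In particular $h$ extends to virtual representations.

\smallskip
(H2) \emph{If $\overline V$ is the reduction of a stable lattice $\Lambda$ in $V$, then $h(\overline V)=h(V)$.} Indeed, work over a finite extension of $\QQ_q$ with uniformizer $\varpi$. There are exact sequences
$$0\to H^i(\Lambda)/\varpi\to H^i(\Lambda/\varpi)\to H^{i+1}(\Lambda)[\varpi]\to0.$$
For a Hecke module $M$ of finite length, $M/\varpi$ and $M[\varpi]$ have the same composition factors. So the torsion cancels in the alternating sum.

\smallskip
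(H3) \emph{We have $\deg h(V)=\mu\dim V+\sum_\gamma c_\gamma\tr V(\gamma)$ in characteristic zero.} Here $\gamma$ runs over a fixed finite set of nontrivial torsion elements of the $\Gamma_j$, and the $c_\gamma$ are fixed. The constant $\mu>0$ is $(-1)^\delta$ times the sum of the orbifold Euler characteristics of the $\Gamma_j$. To see this, write the dimension of each space of invariants as an average of traces.

\smallskip
For even integers $w_\tau\geq2$ indexed by all embeddings $\tau\colon F\to\Qq$, let
$$V_w=\bigotimes_\tau\big(\Sym^{w_\tau-2}\otimes{\det}^{1-w_\tau/2}\big)^\tau,$$
on which $K$ acts through the places above $q$. For $\fa\mid\nn$, let $I(\fa)\subseteq K$ be the subgroup that is upper triangular modulo $\fa$.

\smallskip
(H4) \emph{If $\sigma$ is induced to $K$ from a character of $I(\fa)$ that factors through reduction modulo $\fa$, then}
$$h(\sigma\otimes V_w)=\sum_\pi\dim(\pi^\infty\otimes\sigma)^K\,[\pi]+O(2^{\omega(\nn)}).$$
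The sum is over cuspidal representations of $\PGL_2(\AAA_F)$ of weight $w$. The eigensystem $[\pi]$ is the reduction of $\pp\mapsto\Nm\pp^{1/2}\lambda_\pi(\pp)$, and the error is measured by $\|\cdot\|$. This is the Eichler--Shimura--Matsushima decomposition together with the Jacquet--Langlands correspondence. The error has two sources. One-dimensional automorphic representations contribute $O(1)$, since $\sigma$ determines their restriction to $K$. When $F=\QQ$ there is also Eisenstein cohomology, of dimension at most the number of cusps of $\Gamma_0(\fa)$.

\subsection{Selecting Newforms}
For $\fa\mid\nn$ define the virtual representation
$$\nu_\fa=\bigotimes_{\pp\mid\fa}\big(\Ind_{I(\pp)}^K\mathbf 1-2\cdot\mathbf 1\big).$$
Its virtual dimension is $\varphi(\fa)=\prod_{\pp\mid\fa}(\Nm\pp-1)$. It is a signed sum of $3^{\omega(\fa)}$ representations of the kind in (H4), of total dimension $\psi(\fa)=\prod_{\pp\mid\fa}(\Nm\pp+3)$. By the theory of local newvectors, the factor at $\pp$ gives a generic $\pi_\pp$ multiplicity $1$ if its conductor is $\pp$, and multiplicity $0$ otherwise. Hence
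\begin{equation}\label{new}
\sum_{\pi\in B(\nn)}[\pi]=h(\nu_\nn\otimes V_k)+O(N^{1/2}).
\end{equation}
Two elements of $B(\nn)$ are congruent exactly when they have the same eigensystem.

Each $\gamma$ in (H3) is nontrivial modulo $\pp$ for all but finitely many $\pp$, and then has at most two fixed points on $\mathbb P^1(\oo/\pp)$. So $\tr\nu_\fa(\gamma)\ll2^{\omega(\fa)}$. Taking degrees in \eqref{new} and using Mertens' theorem gives
\begin{equation}\label{dim}
\#B(\nn)=\mu(k-1)^n\varphi(\nn)+O(N^{1/2}),\qquad \frac N{\log\log N}\ll\#B(\nn)\ll N.
\end{equation}
This count uses only characteristic zero, so it holds for every squarefree $\nn$ of large norm.

\begin{proof}[Proof of Proposition \ref{classes}]
Put $E=q^{e-1}\psi(\mm)+N^{1/2}$. By Mertens' theorem $\psi(\mm)\ll\varphi(\mm)(\log\log N)^4$. Since $q\geq\log N$, it follows from \eqref{dim} that $E=o(\#B(\nn))$.

Factor $V_k=V_\Sigma\otimes V'$ according to whether $\tau\in\Sigma$. The reduction of $V_\Sigma$ is $\overline V_\Sigma$. Let $\widetilde P_m$ be induced from the Teichm\"uller lift of $\alpha^m$, and define
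$$X_m=h(\widetilde P_m\otimes\nu_\mm\otimes V').$$
We have $\nu_\fs=\widetilde P_0+O(q^{e-1})$. Combining \eqref{new}, (H1), (H2) and Lemma \ref{local}, we obtain
\begin{equation}\label{decomp}
\sum_{\pi\in B(\nn)}[\pi]=\sum_{m\in\{-r,\dots,r\}^\Sigma}X_m+O(E)=\sum_{m\in\{0,\dots,r\}^\Sigma}2^{s(m)}X_m+O(E),
\end{equation}
where $s(m)$ is the number of nonzero coordinates of $m$.

The representation $V'$ is $V_w$ for the weight with $w_\tau=2$ on $\Sigma$ and $w_\tau=k$ elsewhere. The multiplicities assigned by $\nu_\mm$ are nonnegative. So (H4) shows that $X_m=X_m^++O(E)$ with $X_m^+$ effective.

All the $\widetilde P_m$ have the same dimension, and $|\tr\widetilde P_m(\gamma)|\leq2^e$ for the elements $\gamma$ in (H3). Hence the numbers $\deg X_m$ agree up to $O(E)$. There are $(k-1)^e$ of them, so the first equality in \eqref{decomp} gives
$$\deg X_m^+=(k-1)^{-e}\#B(\nn)+O(E).$$

Replace $X_m$ by $X_m^+$ in \eqref{decomp}. With $O(E)$ exceptions, every eigensystem on the left occurs in one of the $(k/2)^e$ effective elements $X_m^+$ on the right. This proves (1). For $m\neq0$ the coefficient $2^{s(m)}$ is even. So, with $O(E)$ exceptions, every eigensystem of odd multiplicity occurs in $X_0^+$. This proves (2).
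\end{proof}

\section{Linear Independence of Hecke Eigenvalues}\label{s5}

Lemma \ref{det} is useful only if $Y$ is small. We show that, outside a small exceptional set, $Y$ may be taken polynomial in $\#T$ and $\log N$.

\begin{prop}\label{indep}
There is a constant $C_1$ such that, for large $N$, there is a set $\EE\subseteq B(\nn)$ with $\#\EE\leq N^{1/4}$ and the following property. For every prime $q\mid N$ and every $T\subseteq B(\nn)\setminus\EE$ of cardinality $s\geq1$, the matrix $(\lambda_\pi(\pp))$, with $\pi\in T$, $\pp\nmid q\nn$ and $\Nm\pp\leq(s\log N)^{C_1}$, has rank $s$.
\end{prop}

We use the following zero density estimate.

\begin{thm}[Thorner--Zaman \cite{TZ21}]\label{density}
Fix $F$ and $j\geq1$. There is a constant $b$ such that, for $Q,H\geq1$ and $0\leq\beta\leq1$, the following holds. As $\Pi$ runs over the cuspidal representations of $\GL_j(\AAA_F)$ with central character of finite order and analytic conductor at most $Q$, the functions $L(z,\Pi)$ have in total $O_{F,j}((QH)^{b\beta})$ zeros with $\operatorname{Re}z>1-\beta$ and $|\operatorname{Im}z|\leq H$.
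\end{thm}

\begin{proof}[Proof of Proposition \ref{indep}]
Let $\XX$ be the finite group of Hecke characters $\eta$ with $\eta^2=1$ that are unramified at all finite places. If two elements of $B(\nn)$ are twists of one another, the twisting character lies in $\XX$, because the central characters are trivial and the conductors are squarefree.

Each $\pi\in B(\nn)$ is a twist of Steinberg at the primes dividing $\nn$, so it is not dihedral. Therefore $\Ad\pi\otimes\eta$ is cuspidal on $\GL_3$ for $\eta\in\XX$ \cite{GJ78}. If $\pi'\in B(\nn)$ is not a twist of $\pi$, then $\pi\boxtimes\pi'$ is cuspidal on $\GL_4$ \cite[Theorem M]{Ram00}. All these representations are tempered, and have analytic conductor $O(N^4)$.

Each of them arises from only $O(1)$ choices of $(\pi,\eta)$ or $(\pi,\pi')$. Indeed, $\Ad\pi$ determines $\pi$ up to twist \cite[Theorem 4.1.2]{Ram00}. The exterior squares of the Satake parameters of $\pi\boxtimes\pi'$ are the Satake parameters of $\Ad\pi\boxplus\Ad\pi'$, and these determine the pair $\{\Ad\pi,\Ad\pi'\}$ by \cite{JS81}.

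Apply Theorem \ref{density} with $H=N$ and a sufficiently small fixed $\beta\in(0,1/3)$. Then only $O(N^{1/5})$ of our representations have a zero with $\operatorname{Re}z>1-\beta$ and $|\operatorname{Im}z|\leq N$. Let $\EE$ consist of all newforms involved in one of these exceptions. For large $N$ we have $\#\EE\leq N^{1/4}$.

Fix a smooth function $W\geq0$ supported in $[1,2]$, with integral $1$ and Mellin transform $\widetilde W$. For a function $u$ on primes and $y\geq2$, put
$$S(u)=\sum_{\pp\nmid q\nn}u(\pp)\,W(\Nm\pp/y)\log\Nm\pp.$$
Let $\Pi$ be one of the non-exceptional representations. The explicit formula \cite[Chapter 5]{IK04} gives
$$S(\lambda_\Pi)=-\sum_\rho\widetilde W(\rho)y^\rho+O(y^{1/2}\log y+\log N),$$
where $\rho$ runs over the nontrivial zeros of $L(z,\Pi)$. The error accounts for prime powers, the primes dividing $q\nn$, and the gamma factors. There are $O(\log(N(2+|t|)))$ zeros with imaginary part in $[t,t+1]$, and $\widetilde W$ decays faster than any power in vertical strips. Separating the zeros at height $N$, we find
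\begin{equation}\label{pnt}
S(\lambda_\Pi)\ll y^{1-\beta}\log N+yN^{-2}.
\end{equation}

Now take $y=(s\log N)^{2/\beta}$. Since $s\ll N$ by \eqref{dim}, the right side of \eqref{pnt} is $o(y/s)$ as $N\to\infty$, uniformly in $s$. Consider the $s\times s$ Gram matrix $(S(\lambda_\pi\lambda_{\pi'}))_{\pi,\pi'\in T}$. If $\pi'$ is not a twist of $\pi$, its entry is $S(\lambda_{\pi\boxtimes\pi'})=o(y/s)$. If $\pi'=\pi\otimes\eta$, then $\lambda_\pi\lambda_{\pi'}=\eta+\lambda_{\Ad\pi\otimes\eta}$. By the prime ideal theorem for the finitely many characters in $\XX$, this entry is $(1+o(1))y$ if $\eta=1$, and $o(y)$ otherwise. Each row has at most $\#\XX$ entries of this second kind.

The Gram matrix is therefore strictly diagonally dominant, and so invertible. Hence the vectors $(\lambda_\pi(\pp))$ with $\pp\nmid q\nn$ and $\Nm\pp\leq2y$ are linearly independent. We may take $C_1=1+2/\beta$.
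\end{proof}

\begin{proof}[Proof of Theorem \ref{sparse}]
Take $\EE$ from Proposition \ref{indep} and put $s=\#T$. Passing from $\lambda_\pi(\pp)$ to $a_\pi(\pp)$ only rescales columns. So Lemma \ref{det} applies with $Y=(s\log N)^{C_1}$, and we take logarithms.
\end{proof}

\section{Proof of the Main Theorem}\label{s6}

We first show that a newform of small degree is rarely congruent to one of moderate degree.

\begin{lem}\label{pairs}
Let $C$ be as in Theorem \ref{sparse}, and let $0<c\leq\min(1/4,1/(8C))$. Suppose $N$ is large and $1\leq A\leq c\log q/\log\log N$. Put $D=q^{c/A}$. Then $A\leq D$, and any family of disjoint congruent pairs $\{\pi,\pi'\}$ with $\pi\in B(\nn)_{\leq A}$ and $\pi'\in B(\nn)_{\leq D}$ has at most
$$8Cc\,\#B(\nn)+N^{1/2}$$
members.
\end{lem}

\begin{proof}
The hypothesis on $A$ gives $A\leq\log N\leq D\leq N^{1/4}$. Order each pair as $(\pi,\pi')$ in the manner stated. At most $D\cdot\#\EE\leq N^{1/2}$ newforms of degree at most $D$ have a Galois conjugate in $\EE$. Discard the pairs that contain one of them.

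Let $O$ be a Galois orbit, and let $t$ be the number of remaining pairs whose second member lies in $O$. Suppose $t\geq1$, so that $t\leq\#O\leq D$. Let $T$ be the union of $O$ and the orbits of the $t$ first members. Then $T$ is Galois-stable, avoids $\EE$, and contains these $t$ pairs. Moreover
$$\#T\leq\#O+tA\leq2AD,\qquad\log(\#T\cdot\log N)\leq4\log D=\frac{4c\log q}{A}.$$
Theorem \ref{sparse} now gives
$$t\leq\frac{4Cc}{A}(\#O+tA)\leq4Cc\,\#O+\frac t2.$$
Hence $t\leq8Cc\,\#O$. Summing over the orbits finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $c$ as in Lemma \ref{pairs}, with $32Cc\leq\epsilon$ in addition. The existence of $A$ in the stated range forces $q\geq\log N$, so Proposition \ref{classes} applies. By \eqref{dim}, a family of pairs as in Lemma \ref{pairs} covers at most $(\epsilon/2+o(1))\#B(\nn)$ newforms.

For \eqref{mainA}, pair off the elements of $B(\nn)_{\leq A}$ inside each congruence class, leaving at most one per class. Since $A\leq D$, Lemma \ref{pairs} bounds the number of paired forms. Proposition \ref{classes}(1) bounds the number of unpaired forms.

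For \eqref{mainB}, pair off all elements of $B(\nn)$ inside each congruence class, leaving one in each class of odd cardinality. An element of $B(\nn)_{\leq A}$ is then of one of three kinds.
\begin{itemize}
\item It is unpaired. Proposition \ref{classes}(2) bounds the number of these.
\item Its partner has degree at most $D$. Lemma \ref{pairs} bounds the number of these.
\item Its partner has degree greater than $D$. There are at most $\#B(\nn)_{>D}$ of these.
\end{itemize}
Adding the three bounds gives \eqref{mainB}.
\end{proof}

We end with three consequences. The first concerns newforms of bounded degree, and allows the level to be divisible by all small primes.

\begin{cor}\label{bounded}
Let $\nn$ run through a sequence of squarefree levels with $N\to\infty$, and suppose that $q^e\mid N$ for primes $q$ with $\log q/\log\log N\to\infty$, where $e\geq1$ is fixed. Then, for every fixed $A$,
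$$\limsup\frac{\#B(\nn)_{\leq A}}{\#B(\nn)}\leq\Big(\frac k{2k-2}\Big)^e\leq\Big(\frac23\Big)^e.$$
\end{cor}

\begin{proof}
For each $\epsilon>0$, the number $A$ eventually lies in the range of Theorem \ref{main}.
\end{proof}

\begin{cor}
Let $F=\QQ$ and $\epsilon>0$. For all squarefree $N$ outside a set of density zero, a proportion at least $\frac{k-2}{2k-2}-\epsilon$ of the newforms of weight $k$ and level $\Gamma_0(N)$ have degree $\gg_{k,\epsilon}\log N/(\log\log N)^2$.
\end{cor}

\begin{proof}
By Dickman's theorem, almost every integer $N$ has a prime factor $q$ with $\log q\geq\log N/\log\log N$. Apply \eqref{mainA}.
\end{proof}

\begin{cor}\label{mean}
For a sequence of levels as in Corollary \ref{bounded},
$$\frac1{\#B(\nn)}\sum_{\pi\in B(\nn)}\log[\QQ(\pi):\QQ]\geq\Big(1-\frac1{(k-1)^e}-o(1)\Big)\log\Big(\frac{\log q}{\log\log N}\Big).$$
\end{cor}

\begin{proof}
Fix $\epsilon>0$ and take $A=c\log q/(2\log\log N)$. Then $A\to\infty$, and $q^{c/A}=(\log N)^2\geq A^2$. Let $u$ and $v$ be the proportions of newforms of degree at most $A$ and greater than $q^{c/A}$. The mean of the logarithm of the degree is at least
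$$(1-u-v)\log A+2v\log A=(1-u+v)\log A.$$
By \eqref{mainB}, $u-v\leq(k-1)^{-e}+\epsilon$. Since $\epsilon$ is arbitrary, the result follows.
\end{proof}

\begin{thebibliography}{Ram00}

\bibitem[AS86]{AS86} A. Ash and G. Stevens, \emph{Modular forms in characteristic $\ell$ and special values of their $L$-functions}, Duke Math. J. \textbf{53} (1986), 849--868.

\bibitem[BS00]{BS00} M. Bardoe and P. Sin, \emph{The permutation modules for $\GL(n+1,\mathbb F_q)$ acting on $\mathbb P^n(\mathbb F_q)$ and $\mathbb F_q^{n+1}$}, J. London Math. Soc. \textbf{61} (2000), 58--80.

\bibitem[BPR]{BPR} S. Bettin, C. Perret-Gentil and M. Radziwi\l\l, \emph{A note on the dimension of the largest simple Hecke submodule}, arXiv:1810.02006.

\bibitem[BM16]{BM16} N. Billerey and R. Menares, \emph{On the modularity of reducible mod $l$ Galois representations}, Math. Res. Lett. \textbf{23} (2016), 15--41.

\bibitem[Bin17]{Bin17} J. Binder, \emph{Fields of rationality of cusp forms}, Israel J. Math. \textbf{222} (2017).

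\bibitem[Bla06]{Bla06} D. Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, in Noncommutative Geometry and Number Theory, Vieweg (2006), 35--56.

\bibitem[CS04]{CS04} F. Calegari and W. Stein, \emph{Conjectures about discriminants of Hecke algebras of prime level}, arXiv:math/0406243.

\bibitem[CG26]{CG26} A. Conti and P. M. Gr\"af, \emph{$\mathcal L$-invariants and deep congruences between newforms}, arXiv:2602.15211.

\bibitem[DJR15]{DJR15} L. Dieulefait, J. Jim\'enez Urroz and K. Ribet, \emph{Modular forms with large coefficient fields via congruences}, Res. Number Theory \textbf{1} (2015).

\bibitem[DK00]{DK00} W. Duke and E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. \textbf{139} (2000), 1--39.

\bibitem[GJ78]{GJ78} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{11} (1978), 471--542.

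\bibitem[IK04]{IK04} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., Providence (2004).

\bibitem[JS81]{JS81} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic forms II}, Amer. J. Math. \textbf{103} (1981), 777--815.

\bibitem[KM02]{KM02} E. Kowalski and P. Michel, \emph{Zeros of families of automorphic $L$-functions close to $1$}, Pacific J. Math. \textbf{207} (2002), 411--431.

\bibitem[LS]{LS} M. Lipnowski and G. Schaeffer, \emph{Detecting large simple rational Hecke modules for $\Gamma_0(N)$ via congruences}, arXiv:1610.09690.

\bibitem[MS09]{MS09} M. R. Murty and K. Sinha, \emph{Effective equidistribution of eigenvalues of Hecke operators}, J. Number Theory \textbf{129} (2009), 681--714.

\bibitem[Ram00]{Ram00} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$}, Ann. of Math. \textbf{152} (2000), 45--111.

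\bibitem[Roy00]{Roy00} E. Royer, \emph{Facteurs $\QQ$-simples de $J_0(N)$ de grande dimension et de grand rang}, Bull. Soc. Math. France \textbf{128} (2000), 219--248.

\bibitem[SZ24]{SZ24} P. Sarnak and N. Zubrilina, \emph{Convergence to the Plancherel measure of Hecke eigenvalues}, Acta Arith. \textbf{214} (2024), 191--213.

\bibitem[Ser97]{Ser97} J.-P. Serre, \emph{R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$}, J. Amer. Math. Soc. \textbf{10} (1997), 75--102.

\bibitem[Shi78]{Shi78} G. Shimura, \emph{The special values of the zeta functions associated with Hilbert modular forms}, Duke Math. J. \textbf{45} (1978), 637--679.

\bibitem[TZ21]{TZ21} J. Thorner and A. Zaman, \emph{An unconditional $\GL_n$ large sieve}, Adv. Math. \textbf{378} (2021), 107529.

\bibitem[Tsa14]{Tsa14} P. Tsaknias, \emph{A possible generalization of Maeda's conjecture}, in Computations with Modular Forms, Springer (2014), 317--329.

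\end{thebibliography}
\end{document}
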